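\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\clm}{c_{\mathrm{LM}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\mord}{\overline{\ord}}
\newcommand{\mA}{\overline{A}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}

\theoremstyle{definition}
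\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}

\begin{document}

\title{On the singularities of semistable normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Odaka's theorem on the singularities of K-semistable
varieties, and its analogue for Mumford's semistable local rings, to
all normal complex varieties, with no hypothesis on the canonical
divisor. In particular, semistable normal Cohen--Macaulay
singularities are Du Bois. We also show that semistable normal
singularities need not be Du Bois in general, nor log canonical for
any boundary.
\end{abstract}

\maketitle

\section{Introduction}

Consider first the affine cone $C(V,L)=\Spec\bigoplus_m H^0(V,L^m)$
over a polarized manifold of dimension $d$. If $K_V\sim_\QQ -rL$, then
the exceptional divisor over the vertex has log discrepancy $r$, and a
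theorem of Odaka says that the cone can appear on a K-semistable
variety only if $r\geq 0$. For most polarizations $K_V$ is not
proportional to $L$. The cone is then not $\QQ$-Gorenstein, and the
usual log discrepancy is undefined. But the number
\begin{equation}\label{eq:slope}
-\frac{K_V\cdot L^{d-1}}{L^d}
\end{equation}
still makes sense, and we will see that its sign still governs
stability.

There is such a number for every exceptional prime divisor $E$ over
every normal variety $X$. Let $R$ be the local ring of $X$ at the
generic point of the center of $E$, and let $\fa_k\subset R$ be the
ideal of functions vanishing to order at least $k$ along $E$. For a
prime divisor $D$ containing the center, we put
$$\mord_E(D)=\lim_{k\to\infty}\frac{k\,e(\fa_k\OO_D)}{e(\fa_k)},$$
where $e$ is the Hilbert--Samuel multiplicity. We give the other prime
divisors the value $0$ and extend linearly. On $\QQ$-Cartier divisors
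this is the usual order of vanishing. If $E$ lies on a model
$f:Y\to X$ and $f_*K_Y=K_X$, the \emph{mean log discrepancy} of $E$ is
$$\mA_X(E)=1+\ord_E(K_Y)-\mord_E(K_X).$$
For the cone it equals \eqref{eq:slope}. Our main result is the
following.

\begin{thm}\label{main}
Let $X$ be a normal complex variety and $x\in X$ a closed point. Assume
one of the following:
\begin{enumerate}
\item $X$ is projective and $(X,L)$ is K-semistable for some ample $L$;
\item $\OO_{X,x}$ is semistable in the sense of Mumford, or merely
lim-stable.
\end{enumerate}
Then $\mA_X(E)\geq 0$ for every exceptional prime divisor $E$ over $X$
whose center contains $x$.
\end{thm}

The stability notions are recalled in Section \ref{sec:stab}. Both
hypotheses hold if $(X,L)$ is asymptotically Chow semistable.

The problem of describing the singularities of semistable varieties
goes back to Mumford \cite[\S3]{Mum}, who attached to it a local
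stability condition. Shah \cite{Shah} studied this condition for
surfaces. Odaka \cite{Oda}, using the models constructed in \cite{OX},
proved that K-semistable $\QQ$-Gorenstein varieties are semi-log
canonical; see also \cite{BHJ}. Ma and Smirnov \cite{MS} introduced
lim-stability and proved the local counterpart. For normal varieties
their results read as follows.

\begin{thm}[{\cite[Theorem 1.2]{Oda}, \cite[Theorem B]{MS}}]\label{known}
A normal $\QQ$-Gorenstein K-semistable variety is log canonical. A
normal, numerically $\QQ$-Gorenstein, lim-stable local ring of a complex
variety is $\QQ$-Gorenstein and log canonical.
\end{thm}

Semistability does not imply the $\QQ$-Gorenstein property
\cite[Theorem 6.2.5]{MS}, so this leaves open what happens for general
normal varieties of dimension at least three. The proofs of Theorem
\ref{known} destabilize by means of the log canonical modification.
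They need its log discrepancy divisor to be both exceptional and
relatively ample, and this uses the hypothesis on $K_X$.

Theorem \ref{main} removes that hypothesis. It has the following
consequences, whose statements do not involve $\mA_X$.

\begin{thm}\label{main_cor}
Let $x\in X$ be as in Theorem \ref{main}, and let $f:Y\to X$ be a log
resolution with reduced exceptional divisor $E_f$. In a neighborhood of
$x$:
\begin{enumerate}
\item $f_*\OO_Y(m(K_Y+E_f))=\OO_X(mK_X)$ for all $m\geq 1$.
\item If $X$ is Cohen--Macaulay, then $X$ is Du Bois.
\item If $X$ is numerically $\QQ$-Gorenstein, then $X$ is
$\QQ$-Gorenstein and log canonical.
\end{enumerate}
\end{thm}

One might expect instead that a semistable normal variety is log
canonical in the sense of de Fernex and Hacon \cite{dFH}, that is, log
canonical for some boundary. This is false, both locally and globally.

\begin{thm}\label{main_cone}
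Let $C$ be a nonhyperelliptic curve of genus $g\geq 3$. The
three-dimensional cone over $(C\times\PP^1,K_C\boxtimes\OO(1))$ is
semistable in the sense of Mumford if and only if $g\leq 7$. It is never
Du Bois, hence not log canonical for any boundary.
\end{thm}

For $g=7$ the multiplicity is $24$, the largest that a semistable
threefold singularity can have.

Let $B=\bigoplus_m H^0(V,L^m)$. The \emph{join}
$J(V,L)=\Proj(B\otimes_\CC B)$, taken with respect to the total degree,
is a normal projective variety locally isomorphic to $V\times C(V,L)$.
The next result shows that the inequality in Theorem \ref{main} is
sharp.

\begin{thm}\label{main_join}
Suppose that $c_1(L)$ contains a K\"ahler metric of constant scalar
curvature. Then $(J(V,L),\OO(1))$ is K-semistable if and only if
$K_V\cdot L^{d-1}\leq 0$.
\end{thm}

This gives K-semistable normal varieties that are not Du Bois. It also
gives K-semistable varieties with rational singularities that are not
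log canonical for any boundary (Examples \ref{ex:nonDB} and
\ref{ex:rational}).

The proof of Theorem \ref{main} does not use the minimal model program.
We destabilize with one of the ideals $\fa_k$. The difficulty is that
the Rees valuations of $\fa_k$ are unknown, and their log discrepancies
may grow with $k$. We bound these by differentiating the generators of
$\fa_k$, and a telescoping sum of multiplicities shows that the error is
negligible for suitable $k$ (Proposition \ref{approx}). This step is a
local analogue, on a singular space, of the special Fujita
approximations that Trusiani \cite{Tru} constructed on smooth projective
varieties. We do not use his theorem.

We do not treat nonnormal varieties. Our examples also leave the
following question open.

\begin{que}
Is there an asymptotically Chow semistable normal projective variety
that is not Du Bois?
\end{que}

\section{Preliminaries}

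All varieties are defined over $\CC$. In Sections 2--4, $X$ is a normal
variety of dimension $N$, and $Z\subset X$ is a subvariety of
codimension $n\geq 2$ and dimension $s=N-n$. We denote by $(R,\fm)$ the
local ring of $X$ at the generic point of $Z$, and by $\ell$ the length
of a module. Canonical divisors on different models are always defined
by the same rational $N$-form.

\subsection{Multiplicities}

For an $\fm$-primary ideal $I$ and a Weil divisor $D=\sum c_jD_j$ on
$X$, put
$$e_I(D)=\sum_{D_j\supset Z}c_j\,e(I\OO_{D_j,Z}).$$
Thus $e_I(\Div h)=e(I;R/hR)$ for $0\neq h\in\fm$.

Let $I,I'$ be $\fm$-primary. Let $Y\to\Spec R$ be the normalized blowup
of $II'$, with $I\OO_Y=\OO_Y(-F)$ and $I'\OO_Y=\OO_Y(-F')$. A Weil
divisor supported on the closed fiber can be intersected with
$(-F)^i(-F')^{n-1-i}$ over the residue field of $R$. The result is
nonnegative if the divisor is effective. Let $G_h$ be the part of
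$\Div_Y(h)$ supported on the closed fiber. The standard
intersection-theoretic description of mixed multiplicities gives, for
$0\leq i\leq n-1$,
\begin{equation}\label{eq:mixed}
\begin{aligned}
F\cdot(-F)^i(-F')^{n-1-i}&=e(I^{[i+1]},I'^{[n-1-i]}),\\
G_h\cdot(-F)^i(-F')^{n-1-i}&=e(I^{[i]},I'^{[n-1-i]};R/hR).
\end{aligned}
\end{equation}

Now let $Y$ be the normalized blowup of $I$ alone. The components $F_i$
of $F$ define the \textbf{Rees valuations} $w_i$ of $I$. We put
$d_i=F_i\cdot(-F)^{n-1}>0$. A special case of \eqref{eq:mixed} is Rees's
formula $\sum d_iw_i(h)=e_I(\Div h)$. It shows that the following number
does not depend on the choice of $K_X$.

\begin{defn}
For an $\fm$-primary ideal $I$, we set
$$\delta(I)=\sum_i d_i\bigl(1+\ord_{F_i}(K_Y)\bigr)-e_I(K_X).$$
\end{defn}

In other words, $\delta(I)=(K_Y+F_\red)\cdot(-F)^{n-1}$. When $X$ is
$\QQ$-Gorenstein, this is a form of the S-coefficient of Shah and Odaka
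\cite{Shah,Oda}.

We will need Cutkosky's formula relating volume and multiplicity.

\begin{thm}[\cite{Cut}]\label{cutkosky}
Let $R'$ be an analytically unramified local ring of dimension
$r\geq 1$. Let $\mathfrak b_k$ be ideals primary to its maximal ideal
with $\mathfrak b_k\mathfrak b_l\subseteq\mathfrak b_{k+l}$. Then
$r!\,\ell(R'/\mathfrak b_k)/k^r$ and $e(\mathfrak b_k)/k^r$ converge to
the same limit. \qed
\end{thm}

\subsection{Semistability}\label{sec:stab}

The \textbf{Lech--Mumford constant} of a local ring $R'$ of dimension
$r$ is
$$\clm(R')=\sup_I\frac{e(I)}{r!\,\ell(R'/I)},$$
where $I$ runs over the ideals primary to the maximal ideal. It is at
least $1$, and it does not increase when a variable is adjoined. The
ring is \textbf{semistable} if $\clm(R'[[t]])=1$ \cite{Mum}. It is
\textbf{lim-stable} if $\clm(R'[[t_1,\dots,t_m]])\to 1$ as $m\to\infty$
\cite{MS}. We use the localization theorem of Ma and Smirnov in the
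following form.

\begin{thm}[\cite{MS}]\label{localize}
If a local ring of a variety is lim-stable, then so are its
localizations at prime ideals. \qed
\end{thm}

A polarized variety $(X,L)$ is \textbf{K-semistable} if every test
configuration $(\XX,\LL)$ has nonnegative Donaldson--Futaki invariant.
We recall two ways to compute this invariant; see \cite{RT} and
\cite[Section 3]{BHJ}.

First, suppose that $\XX$ is the normalized blowup of a
$\CC^*$-invariant ideal on $X\times\Aone$ cosupported in $t=0$, and that
$\LL$ is $L$ minus a positive multiple of the exceptional divisor. For
$k$ large and divisible, write
\begin{align*}
h^0(X,kL)&=a_0k^N+a_1k^{N-1}+\cdots,\\
\dim H^0(X,kL)[t]/H^0(\XX,k\LL)&=b_0k^{N+1}+b_1k^N+\cdots.
\end{align*}
Then the invariant is a positive multiple of $a_0b_1-a_1b_0$.

Second, as $X$ is normal, it suffices to consider normal test
configurations. For these the invariant is a positive multiple of
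\begin{equation}\label{eq:DF}
K_{\overline\XX/\PP^1}\cdot\overline\LL^N
-\frac{N}{N+1}\,\frac{K_X\cdot L^{N-1}}{L^N}\,\overline\LL^{N+1},
\end{equation}
computed on the natural compactification over $\PP^1$. Here the
canonical divisors need only be Weil divisors.

\section{Mean Log Discrepancy}

Let $E$ be a prime divisor over $X$ with center $Z$. Put $v=\ord_E$ and
$\fa_k=\{h\in R\mid v(h)\geq k\}$. By Theorem \ref{cutkosky}, the limits
$$\vol(v)=\lim_{k\to\infty}\frac{e(\fa_k)}{k^n},\qquad
\rho(D)=\lim_{k\to\infty}\frac{e_{\fa_k}(D)}{k^{n-1}}$$
exist for every Weil divisor $D$. Izumi's theorem \cite{Rees} gives a
constant $C$ with $\fa_{Ck}\subseteq\fm^k$ for all $k$, so $\vol(v)>0$.

\begin{defn}
The \textbf{mean order} of $D$ along $E$ is
$\mord_E(D)=\rho(D)/\vol(v)$. If $E$ lies on the normal model $Y$, its
\textbf{mean log discrepancy} is
$$\mA_X(E)=1+\ord_E(K_Y)-\mord_E(K_X).$$
\end{defn}

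The mean order is additive, and it is nonnegative on effective divisors.
Proposition \ref{principal} will show that $\mA_X(E)$ is independent of
the choice of $K_X$. A different additive pullback of Weil divisors,
attached to a resolution, was constructed by Schr\"oer \cite{Sch}.

\subsection{A telescoping estimate}

Fix $0\neq h\in\fm$ and let $c=v(h)$. For $k\geq1$, put
$$T_k=\sum_i d_i\bigl(w_i(\fa_k)+w_i(h)-w_i(\fa_{k+c})\bigr),$$
where the $w_i$ and $d_i$ are those of the ideal $\fa_k$. Since
$h\fa_k\subseteq\fa_{k+c}$, we have $T_k\geq 0$.

\begin{lem}\label{telescope}
We have
$$\limsup_{J\to\infty}\frac1{J^n}\sum_{j=1}^{J-1}T_{jc}\leq
c^{n-1}\bigl(\rho(\Div h)-c\vol(v)\bigr).$$
In particular, $\rho(\Div h)\geq v(h)\vol(v)$.
\end{lem}

\begin{proof}
We use \eqref{eq:mixed} with $I=\fa_k$ and $I'=\fa_{k+c}$. The divisor
$G=G_h+F-F'$ is effective, and $T_k=G\cdot(-F)^{n-1}$ by the projection
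formula. Hence
\begin{align*}
T_k&\leq\sum_{i=0}^{n-1}G\cdot(-F)^i(-F')^{n-1-i}\\
&=\sum_{i=0}^{n-1}e(I^{[i]},I'^{[n-1-i]};R/hR)+e(I)-e(I')\\
&\leq n\,e(\fa_{k+c};R/hR)+e(\fa_k)-e(\fa_{k+c}).
\end{align*}
The last inequality holds because $I'\subseteq I$. Summing over
$k=c,2c,\dots,(J-1)c$ gives
\begin{align*}
\sum_{j=1}^{J-1}T_{jc}
&\leq n\sum_{j=2}^{J}e(\fa_{jc};R/hR)+e(\fa_c)-e(\fa_{Jc})\\
&=\rho(\Div h)c^{n-1}J^n-\vol(v)c^nJ^n+o(J^n).\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{principal}
For every nonzero rational function $h$, we have
$\mord_E(\Div h)=v(h)$.
\end{prop}

\begin{proof}
By additivity we may assume that $h\in\fm$. Suppose first that $R/hR$ is
reduced. Then it is analytically unramified, being excellent. Since
$(\fa_{k+c}:h)=\fa_k$, we have
$$\sum_{j=1}^J\ell\bigl(R/(\fa_{jc}+hR)\bigr)=\ell(R/\fa_{Jc}).$$
Apply Theorem \ref{cutkosky} to $R/hR$ and to $R$, and compare the
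coefficients of $J^n$. This gives $\rho(\Div h)=c\vol(v)$.

For arbitrary $h$, let $g$ be a general linear combination of generators
of the radical of $(h)$ on an affine neighborhood of the generic point
of $Z$. It vanishes to order one along each component of $\Div h$. The
rest of its divisor is reduced by Bertini's theorem. As $R$ is normal,
$R/gR$ is reduced. Write $g^m=hh'$ with $h'\in R$. The inequality of
Lemma \ref{telescope} holds for both $h$ and $h'$, trivially so if $h'$
is a unit. The sum of these two inequalities is an equality by the first
case. So each of them is an equality.
\end{proof}

Recall that the pullback of a Weil divisor in \cite{dFH} has coefficient
$\ord_E(f^*D)=\lim_m v(\OO_X(-mD))/m$.

\begin{lem}\label{sandwich}
We have $-\ord_E(f^*(-D))\leq\mord_E(D)\leq\ord_E(f^*D)$. Both are
equalities if $D$ is numerically $\QQ$-Cartier.
\end{lem}

\begin{proof}
A local section $g$ of $\OO_X(-mD)$ satisfies $\Div g\geq mD$, so
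$v(g)\geq m\,\mord_E(D)$ by Proposition \ref{principal}. This is the
second inequality, and the first follows on replacing $D$ by $-D$. If
$D$ is numerically $\QQ$-Cartier, then $f^*(-D)=-f^*D$ by
\cite[Proposition 5.9]{BdFFU}.
\end{proof}

\begin{ex}\label{ex:cone}
Let $X=C(V,L)$, let $Y$ be the total space of $L^{-1}$, and let
$E\cong V$ be the zero section. For $k$ large and divisible, $Y$ is the
normalized blowup of $\fa_k$, with $F=kE$. Thus $\vol(v)=L^d$, and
adjunction gives
$$k^dL^d\bigl(1+\ord_E(K_Y)\bigr)-e_{\fa_k}(K_X)=(K_Y+E)\cdot(-kE)^d
=-k^d\,K_V\cdot L^{d-1}.$$
Hence $\mA_X(E)$ is the number \eqref{eq:slope}.
\end{ex}

\subsection{Approximation by valuation ideals}

\begin{prop}\label{approx}
We have
$$\liminf_{k\to\infty}\frac{\delta(\fa_k)}{k^{n-1}}\leq\mA_X(E)\vol(v).$$
\end{prop}

\begin{proof}
\emph{Step 1.} We choose a canonical divisor. Take $y_1,\dots,y_s\in R$
whose residues form a transcendence basis of $R/\fm$ over $\CC$, and
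write $dy=dy_1\wedge\dots\wedge dy_s$. Let $x_1$ be a uniformizer of the
valuation ring $\OO_v$. Let $x_2,\dots,x_n$ be units of $\OO_v$ such
that $y_1,\dots,y_s,x_2,\dots,x_n$ give a transcendence basis of its
residue field. The $dy_i$ and $dx_j$ form a basis of
$\Omega_{\OO_v/\CC}$. We define all canonical divisors by the form
$$\sigma=dy\wedge\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}.$$
It has a simple pole along $E$, so $\mA_X(E)\vol(v)=-\rho(K_X)$.

The derivations $\xi_j=x_j\,\partial/\partial x_j$ preserve $\OO_v$ and
its maximal ideal. Thus $v(\xi_jg)\geq v(g)$ for all $g$. Since $R$ is a
localization of a finitely generated algebra, there is $0\neq h\in\fm$
with $h\xi_j(R)\subseteq R$ for all $j$. With $c=v(h)$, we obtain
\begin{equation}\label{eq:derive}
h\,\xi_j(\fa_k)\subseteq\fa_{k+c}.
\end{equation}

\emph{Step 2.} We bound the order of $\sigma$ along the Rees valuations
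$w_i=\ord_{F_i}$ of $\fa_k$. Let $g_1,\dots,g_n$ generate a reduction of
$\fa_k$. They generate the relatively ample line bundle $\OO_Y(-F)$ on
the normalized blowup. So they define a finite morphism
$F_i\to\PP^{n-1}_{R/\fm}$, which is surjective for dimension reasons.
Therefore $w_i(g_l)=w_i(\fa_k)>0$ for all $l$, and the residues of
$y_1,\dots,y_s,g_2/g_1,\dots,g_n/g_1$ on $F_i$ are algebraically
independent. Consider
$$\tau=dy\wedge\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_n}{g_n}
=\frac{\det(\xi_jg_l)}{g_1\cdots g_n}\,\sigma.$$
This form has at most a simple pole along $F_i$. Its residue is
$$\pm\,w_i(\fa_k)\,dy\wedge d\log(g_2/g_1)\wedge\dots\wedge
d\log(g_n/g_1),$$
which is nonzero in characteristic zero. So $\ord_{F_i}(\tau)=-1$.
Together with \eqref{eq:derive}, this gives
\begin{align*}
1+\ord_{F_i}(\sigma)&=n\,w_i(\fa_k)-w_i\bigl(\det(\xi_jg_l)\bigr)\\
&\leq n\bigl(w_i(\fa_k)+w_i(h)-w_i(\fa_{k+c})\bigr).
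\end{align*}
Multiplying by $d_i$ and summing, we get
$$\delta(\fa_k)\leq nT_k-e_{\fa_k}(K_X).$$

\emph{Step 3.} By Lemma \ref{telescope} and Proposition \ref{principal},
$\sum_{j<J}T_{jc}=o(J^n)$. Since $T_k\geq0$, the ratio $T_k/k^{n-1}$
tends to $0$ along a subsequence. As $e_{\fa_k}(K_X)/k^{n-1}$ converges
to $\rho(K_X)$, the proposition follows.
\end{proof}

\section{Semistable Varieties}

We now show that either kind of semistability forces $\delta(I)\geq 0$.
The test configurations below are of the type used in \cite{RT,Oda}, and
the local argument follows \cite{MS}. We give the computation in full,
because no pullback of $K_X$ is available.

Suppose that $X$ is projective and $L$ is ample. Extend an $\fm$-primary
ideal $I$ to an ideal sheaf $\II$ with cosupport $Z$. Let $\pi:Y\to X$
be its normalized blowup, with $\II\OO_Y=\OO_Y(-F)$. We write $L$ also
for $\pi^*L$. After replacing $L$ by a multiple, $L-F$ is ample. For
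real $\lambda>0$ put
$$\II_\lambda=\pi_*\OO_Y(-\lceil\lambda F\rceil),$$
and put $\II_\lambda=\OO_X$ for $\lambda\leq0$. Let
$I_\lambda\subseteq R$ be the stalk of $\II_\lambda$. For integers $k$
and $u\geq0$, define
$$P(k,u)=\int_0^u\bigl(\chi(X,kL)-\chi(Y,kL-\lceil\lambda F\rceil)\bigr)
\,d\lambda.$$

\begin{lem}\label{RR}
The function $P$ is a polynomial of degree at most $N+1$. Put
$\gamma=(L^s\cdot Z)/s!$. The homogeneous parts of $P$ of degrees $N+1$
and $N$ satisfy
\begin{align*}
P_{N+1}(k,u)&\equiv\gamma\,\frac{e(I)}{(n+1)!}\,k^su^{n+1}
\pmod{u^{n+2}},\\
P_N(k,u)&\equiv\gamma\,\frac{\delta(I)}{2\cdot n!}\,k^su^n
\pmod{u^{n+1}}.
\end{align*}
Moreover, for real $u\to\infty$,
\begin{equation}\label{eq:local}
\int_0^u\ell(R/I_\lambda)\,d\lambda
=\frac{e(I)}{(n+1)!}u^{n+1}+\frac{\delta(I)}{2\cdot n!}u^n+O(u^{n-1}).
\end{equation}
\end{lem}

\begin{proof}
Write $\lambda=j+\theta$ with $j$ an integer and $0<\theta\leq1$. Then
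$\lceil\lambda F\rceil=jF+\lceil\theta F\rceil$, and only finitely many
divisors $\lceil\theta F\rceil$ occur. So $P$ is a polynomial. By
Riemann--Roch on the normal variety $Y$, the number
$\chi(Y,kL-\lceil\lambda F\rceil)$ equals
$$\frac{(kL-\lambda F)^N}{N!}
-\frac{\bigl(\tfrac12K_Y+\lceil\theta F\rceil-\theta F\bigr)\cdot
(kL-\lambda F)^{N-1}}{(N-1)!}$$
up to a polynomial in $(k,j)$ of degree at most $N-2$, with coefficients
bounded in $\theta$. The average of $\lceil\theta F\rceil-\theta F$ over
$\theta$ is $\frac12F_\red$. Hence
\begin{align*}
P_{N+1}&=\frac1{N!}\int_0^u\bigl((kL)^N-(kL-\lambda F)^N\bigr)d\lambda,\\
P_N&=\frac1{2(N-1)!}\int_0^u\bigl((K_Y+F_\red)\cdot(kL-\lambda F)^{N-1}
-K_X\cdot(kL)^{N-1}\bigr)d\lambda.
\end{align*}
Expand the integrands in powers of $\lambda$. The constant terms cancel.
Any product containing $F$ and more than $s$ factors $L$ vanishes,
because $\pi(F)=Z$. The products with exactly $s$ factors $L$ are
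computed over the generic point of $Z$:
\begin{align*}
-(-F)^n\cdot L^s&=e(I)\,(L^s\cdot Z),\\
(K_Y+F_\red)\cdot(-F)^{n-1}\cdot L^s&=\delta(I)\,(L^s\cdot Z).
\end{align*}
This proves the two congruences.

For $\lambda\gg0$ the higher direct images of
$\OO_Y(-\lceil\lambda F\rceil)$ vanish. The integrand defining $P$ is
then the Hilbert polynomial of $\OO_X/\II_\lambda$, in which $k^s$ has
coefficient $\gamma\,\ell(R/I_\lambda)$. Comparing coefficients of $k^s$
gives \eqref{eq:local} for integers $u$. It extends to real $u$ since
$\ell(R/I_\lambda)=e(I)\lambda^n/n!+O(\lambda^{n-1})$.
\end{proof}

\begin{prop}\label{K_delta}
If $(X,L)$ is K-semistable, then $\delta(I)\geq0$ for every
$\fm$-primary ideal $I$.
\end{prop}

\begin{proof}
Let $M$ be a common multiple of the coefficients of $F$. Let $\XX$ be
the normalized blowup of $X\times\Aone$ along $\II+(t^M)$, with
exceptional Cartier divisor $\mathcal F$. For small rational $c>0$, the
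divisor $\LL=L-c\mathcal F$ defines a test configuration. The integral
closure of $(\II+(t^M))^{j}$ is $\bigoplus_{l\geq0}\II_{j-l/M}\,t^l$,
and $\II_\lambda$ is constant on each interval $((l-1)/M,l/M]$. So, for
divisible $k$, the codimension of $H^0(\XX,k\LL)$ in $H^0(X,kL)[t]$ is
$$M\int_0^{ck}\bigl(h^0(X,kL)-h^0(Y,kL-\lceil\lambda F\rceil)\bigr)
\,d\lambda.$$

For $j_0\leq j\leq k$, the divisor $kL-jF$ is the sum of $j_0(L-F)$ and
a nef divisor. By Fujita's vanishing theorem we may therefore replace
$h^0$ by $\chi$ for $\lambda\geq\lambda_0$, where $\lambda_0$ does not
depend on $k$. For $\lambda\leq\lambda_0$ both integrands are
$O(k^{N-1})$. Thus the codimension is $MP(k,ck)+O(k^{N-1})$. By Lemma
\ref{RR},
$$b_0=O(c^{n+1}),\qquad
b_1=M\gamma\,\frac{\delta(I)}{2\cdot n!}\,c^n+O(c^{n+1}).$$
As $a_0b_1-a_1b_0\geq0$ for all small rational $c>0$, we get
$\delta(I)\geq0$.
\end{proof}

\begin{prop}\label{lim_delta}
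If $R$ is lim-stable, then $\delta(I)\geq0$ for every $\fm$-primary
ideal $I$.
\end{prop}

\begin{proof}
The ring $R$ is a local ring of some normal projective variety, so
\eqref{eq:local} applies. For positive integers $r,u,T$, let
$J\subset R[[t_1,\dots,t_r]]$ be the ideal of series whose coefficient
of $t^\alpha$ lies in $I_{u-|\alpha|/T}$ for every $\alpha$. It contains
$I^u+(t_1,\dots,t_r)^{Tu}$ and is integral over this ideal. Hence
$e(J)=e(I)u^n(Tu)^r$. On the other hand,
$$\lim_{T\to\infty}\frac1{T^r}\sum_{\alpha}\ell(R/I_{u-|\alpha|/T})
=\int_0^u\ell(R/I_\lambda)\frac{(u-\lambda)^{r-1}}{(r-1)!}\,d\lambda.$$
It follows that
$$\frac{e(I)\,u^{n+1}}{\clm(R[[t_1,\dots,t_r]])}\leq
\frac{(n+r)!}{(r-1)!}\int_0^u\ell(R/I_\lambda)
\Bigl(1-\frac\lambda u\Bigr)^{r-1}d\lambda.$$
Fix a positive integer $\beta$, put $u=r\beta$, divide by $r^{n+1}$ and
let $r\to\infty$. Lim-stability and dominated convergence give
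$$e(I)\beta^{n+1}\leq\int_0^\infty\ell(R/I_\lambda)
\exp(-\lambda/\beta)\,d\lambda.$$
By \eqref{eq:local} and integration by parts, the right side is
$$e(I)\beta^{n+1}+\tfrac12\delta(I)\beta^n+O(\beta^{n-1}).$$
Letting $\beta\to\infty$, we obtain $\delta(I)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$ be the center of $E$. In case (2), the ring $R$ is lim-stable by
Theorem \ref{localize}. In both cases $\delta(\fa_k)\geq0$ for all $k$,
by Proposition \ref{K_delta} or \ref{lim_delta}. Proposition
\ref{approx} then gives $\mA_X(E)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_cor}]
Shrink $X$ so that the center of every component $E$ of $E_f$ contains
$x$. Let $\omega$ be a nonzero section of $\OO_X(mK_X)$ on an open set
meeting this center, viewed as a rational $m$-canonical form. By
Proposition \ref{principal} and Theorem \ref{main},
$$\ord_E(\omega)+m=m\,\mA_X(E)+\mord_E(\Div_X\omega)\geq0.$$
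This proves (1).

A normal Cohen--Macaulay variety is Du Bois if and only if
$f_*\omega_Y(E_f)=\omega_X$ \cite[Theorem 1.1]{KSS}. So (2) follows from
(1).

In (3), Lemma \ref{sandwich} shows that $\mA_X(E)$ is the coefficient of
$E$ in $K_Y+E_f-f^*K_X$. Thus $X$ is numerically log canonical. By a
result of Zhang \cite[Proposition 3.5]{Zha}, such a variety is
$\QQ$-Gorenstein, and it is then log canonical.
\end{proof}

Theorem \ref{main} is strictly stronger than Theorem \ref{main_cor}(1).
Indeed, let $C$ be a curve of genus $g\geq2$, let $V=C\times\PP^1$, and
let $L$ have bidegree $(p,q)$ with $0<p<q(g-1)$. As $K_V$ is not big,
$H^0(V,mK_V-jL)=0$ for $m,j>0$. So all pluricanonical forms on $C(V,L)$
have at most logarithmic poles along $E$. But $K_V\cdot L>0$, so
$\mA_X(E)<0$.

\section{Cones and Joins}

\subsection{A semistable cone that is not Du Bois}

Let $C$ be a nonhyperelliptic curve of genus $g\geq3$, and put
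$b=2g-2$. For every $m\geq1$, the embedding of $C$ by $|mK_C|$ is Chow
semistable. This is \cite[Theorem 4.15]{Mum} for $m\geq2$, and follows
from Clifford's theorem and \cite[Theorem 4.12]{Mum} for $m=1$. By
Mumford's numerical criterion \cite[Theorem 2.9]{Mum}, it means the
following.

\begin{lem}\label{chow}
Let $W\subseteq H^0(mK_C)[t]$ be a $t$-graded $\CC[t]$-submodule of
finite codimension $w$. Let $S\to C\times\PP^1$ be a sequence of point
blowups over $t=0$, such that $W$ generates a line bundle
$\OO_S(mK_C-D)$ over $\Aone$, with $D\geq0$ supported over $t=0$. Then
$$0\leq-(mK_C-D)^2\leq\frac{2mb}{h^0(mK_C)}\,w.$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{main_cone}]
An isolated singularity with log resolution $f:Y\to X$ and reduced
exceptional fiber $E$ is Du Bois only if $R^if_*\OO_Y\to H^i(E,\OO_E)$
is bijective for all $i>0$ \cite{Ste}. For a cone this says that
$H^i(V,L^m)=0$ for $i,m>0$. Here $H^1(V,L)=H^1(K_C)\otimes\CC^2\neq0$.
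So the cone is not Du Bois, and by \cite{KK} no boundary makes it log
canonical. Its multiplicity is $L^2=4g-4$. For $g\geq8$ this exceeds
$4!$, and the maximal ideal violates semistability.

Assume now that $g\leq7$. For $a=(a_1,a_2)$ write $|a|=a_1+a_2$. The
coordinate ring of the product of the cone with $\Aone$ is
$$A=\bigoplus_{a\in\NN^2}H^0(|a|K_C)[t]\,z^a.$$
We must prove that $e(I)\leq4!\,\ell(A/I)$ for every ideal $I$ primary
to the irrelevant maximal ideal. Passing to an initial ideal preserves
the colength and does not decrease the multiplicity. So we may assume
that $I=\bigoplus I_az^a$, where each $I_a$ is $t$-graded. Let $w(a)$ be
the codimension of $I_a$ in $H^0(|a|K_C)[t]$. Choose $m_0$ with $w(a)=0$
for $|a|\geq m_0$.

\emph{Step 1.} We attach a convex function to $I$. Choose one surface
$S$ as in Lemma \ref{chow} for all the $I_a$, and let $S^\circ$ be its
part over $\Aone$. Let $M_a=|a|K_C-D_a$ be the divisor generated by
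$I_a$. Let $\Phi$ be the class of a fiber of $S\to\PP^1$. Then
$M_a\cdot\Phi=b|a|$ and $M_0\equiv-w(0)\Phi$. Put
$$\psi(0)=w(0),\qquad \psi(a)=-\frac{M_a^2}{2b|a|}\quad(a\neq0).$$
By Lemma \ref{chow},
\begin{equation}\label{eq:psi}
0\leq h^0(|a|K_C)\,\psi(a)\leq w(a).
\end{equation}
The class $M_a+\psi(a)\Phi$ is zero for $a=0$. Otherwise it has square
zero and positive intersection with $\Phi$. By the Hodge index theorem,
these classes and $K_C$ lie in the closure of the positive cone of $S$.
So every nonnegative combination of them has nonnegative square.

Let $\Sigma=\{y\in\RR_{\geq0}^2\mid |y|\leq m_0\}$. Let $\varphi$ be the
largest convex function on $\Sigma$ with $\varphi(a)\leq\psi(a)$ at all
lattice points. It is nonnegative and piecewise linear, and it vanishes
where $|y|=m_0$.

\emph{Step 2.} We show that
\begin{equation}\label{eq:integral}
\frac{e(I)}{4!}\leq b\int_\Sigma|y|\,\varphi(y)\,dy.
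\end{equation}
By Rees's theorem on analytically unramified rings, the left side is the
limit of $\ell(A/\overline{I^k})/k^4$, where the bar denotes integral
closure. We estimate this colength in each degree $u\in\NN^2$.

Suppose that $2\leq|u|\leq km_0$. Write $u/k$ as a convex combination
$\sum_{i=1}^3\theta_ia^{(i)}$ of lattice points of $\Sigma$ with
$\varphi(u/k)=\sum\theta_i\psi(a^{(i)})$. Put
$k_i=\lfloor k\theta_i\rfloor$ and $u'=u-\sum k_ia^{(i)}\in\NN^2$. The
part of $I^k$ of degree $u$ contains
$$I_0^3\cdot H^0(|u'|K_C)\cdot\prod_iI_{a^{(i)}}^{k_i}.$$
Over $S^\circ$ these sections generate
$$M=3M_0+|u'|K_C+\sum_ik_iM_{a^{(i)}}=:|u|K_C-D.$$
Every valuation that is nonnegative on $A$ has a center on $S^\circ$. So
the valuative criterion gives
$H^0(S^\circ,M)z^u\subseteq\overline{I^k}$. The colength in degree $u$
is therefore at most $h^0(\OO_D(|u|K_C))$. Since $|u|\geq2$, the group
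$H^1(S^\circ,|u|K_C)$ vanishes, and so does its quotient
$H^1(\OO_D(|u|K_C))$. Hence
$$h^0(\OO_D(|u|K_C))=-\tfrac12M^2-\tfrac12K_S\cdot D=-\tfrac12M^2+O(k),$$
uniformly in $u$. By Step 1, the class
$M+\bigl(3w(0)+\sum k_i\psi(a^{(i)})\bigr)\Phi$ has nonnegative square.
Thus
$$-\tfrac12M^2\leq b|u|\bigl(k\,\varphi(u/k)+3w(0)\bigr).$$

If $|u|>km_0$, then $u$ is a sum of $k$ lattice points $a$ with
$|a|\geq m_0$, and the valuative criterion shows that the colength is
zero. The degrees with $|u|\leq1$ contribute $O(k)$. Altogether,
$$\ell(A/\overline{I^k})\leq
bk\sum_{u\in k\Sigma\cap\NN^2}|u|\,\varphi(u/k)+O(k^3),$$
and \eqref{eq:integral} follows.

\emph{Step 3.} We compare the integral with the colength of $I$.
Triangulate $\Sigma$ by the lines on which $y_1$, $y_2$ or $y_1+y_2$ is
an integer. By convexity, $\varphi$ is at most its linear interpolation
on this triangulation. On a triangle with vertices $a,a',a''$, the
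integral of $|y|$ times the barycentric coordinate of $a$ is
$(2|a|+|a'|+|a''|)/24$. For $1\leq m<m_0$, put
$$p_m=\varphi(m,0)+\varphi(0,m),\qquad
q_m=\sum_{0<i<m}\varphi(i,m-i).$$
Adding up over the triangles, we obtain
$$\int_\Sigma|y|\,\varphi\,dy\leq\frac{\varphi(0)}{12}
+\sum_{m=1}^{m_0-1}\Bigl(\Bigl(\frac m2+\frac1{12}\Bigr)p_m+mq_m\Bigr).$$

We claim that $b$ times the term of level $m$ is at most
$h^0(mK_C)\sum_{|a|=m}\varphi(a)$. For $m=0$ we need $b/12\leq1$, and
for $m=1$ we need $7b/12\leq g$. Each of these is equivalent to
$g\leq7$. For $m\geq2$ we have $h^0(mK_C)=b(m-\frac12)$, and the claim
becomes
$$\frac{q_m}2\leq\Bigl(\frac m2-\frac7{12}\Bigr)p_m.$$
Convexity along the segment $|y|=m$ gives $q_m\leq\frac{m-1}2p_m$, and
$\frac{m-1}4\leq\frac m2-\frac7{12}$ for $m\geq2$. This proves the
claim. With \eqref{eq:psi} and \eqref{eq:integral}, it yields
$e(I)/4!\leq\sum_aw(a)=\ell(A/I)$.
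\end{proof}

\subsection{K-semistable joins}

\begin{lem}\label{limit}
Let $\mu:Y\to X$ be a birational morphism of normal projective
varieties. Let $H$ and $A$ be ample $\QQ$-divisors on $X$ and $Y$
respectively. If $(Y,\mu^*H+\epsilon A)$ is K-semistable for all
rational $\epsilon>0$, then so is $(X,H)$.
\end{lem}

\begin{proof}
Let $(\XX,\LL)$ be a normal test configuration for $(X,H)$. Let $\YY$ be
the normalization of the graph of $Y\times\Aone\dashrightarrow\XX$. It
is finite over $\XX\times Y$. So $(\YY,\LL+\epsilon A)$ is a test
configuration for $(Y,\mu^*H+\epsilon A)$, and the number \eqref{eq:DF}
is nonnegative for it. By the projection formula, this number converges
as $\epsilon\to0$ to the corresponding number for $(\XX,\LL)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_join}]
Let $L_1,L_2$ be the two pullbacks of $L$ to $V\times V$. Let
$Y=\PP(L_1\oplus L_2)$, with tautological class $\xi$. The section ring
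of $\xi$ is $B\otimes B$. So $\xi$ defines a birational morphism
$\mu:Y\to X=J(V,L)$, which contracts the two distinguished sections
$E,E'\cong V\times V$ along the two projections. Near $\mu(E)\cong V$,
the variety $X$ is a Zariski locally trivial bundle over $V$ with fiber
$C(V,L)$. The computation of Example \ref{ex:cone}, over the function
field of $V$, shows that $\mA_X(E)$ equals \eqref{eq:slope}. The
condition $K_V\cdot L^{d-1}\leq0$ is therefore necessary, by Theorem
\ref{main}.

Conversely, assume this condition. Then the constant scalar curvature
$S_V$ of the metric $g_V$ in the class $2\pi c_1(L)$ is nonnegative. We
use the Calabi ansatz, in the form given in \cite[Section 1]{ACGT}. Let
$g_1,g_2$ be the pullbacks of $g_V$, with K\"ahler forms
$\omega_1,\omega_2$. Fix $a>1$. On $Y\setminus(E\cup E')$ consider
$$(a+z)g_1+(a-z)g_2+\frac{dz^2}{\Theta(z)}+\Theta(z)\,\theta^2,
\qquad -1<z<1,$$
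where $\theta$ is a connection form with $d\theta=\omega_1-\omega_2$.
Suppose that $\Theta$ is smooth on $[-1,1]$ and positive in the
interior, with $\Theta(\pm1)=0$ and $\Theta'(\pm1)=\mp2$. Then this
extends to a K\"ahler metric on $Y$ in the class
$2\pi(2\xi+(a-1)(L_1+L_2))$. With $p(z)=(a^2-z^2)^d$, its scalar
curvature is
$$\frac{S_V}{a+z}+\frac{S_V}{a-z}-\frac{(p\Theta)''}{p}.$$

Let $Q$ be the even polynomial with $Q(1)=0$ and
$$Q''(z)=(a^2-z^2)^{d-1}\bigl(2aS_V-S_Y(a^2-z^2)\bigr),$$
where the constant $S_Y$ is determined by $Q'(1)=-2p(1)$. As $S_V\geq0$,
we have $S_Y>0$. So on $[0,1]$ the function $Q''$ changes sign at most
once, and only from negative to positive. Since $Q'(0)=0$ and $Q'(1)<0$,
it follows that $Q'<0$ on $(0,1]$. Hence $Q>0$ on $(-1,1)$, and
$\Theta=Q/p$ gives a metric of constant scalar curvature $S_Y$.

By Donaldson's theorem \cite{Don}, $(Y,2\xi+(a-1)(L_1+L_2))$ is
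K-semistable for every rational $a>1$. Lemma \ref{limit}, applied with
the ample class $A=\xi+L_1+L_2$, completes the proof.
\end{proof}

\begin{ex}\label{ex:nonDB}
Let $C$ be any curve of genus $g\geq2$, and let
$(V,L)=(C\times\PP^1,K_C\boxtimes\OO(1))$. A product metric has constant
scalar curvature, and $K_V\cdot L=2-2g<0$. So $J(V,L)$ is a K-semistable
normal fivefold. It is not Du Bois, because $H^1(V,L)\neq0$.
\end{ex}

\begin{ex}\label{ex:rational}
Let $V$ be the blowup of $\PP^2$ at the sixteen base points of a general
pencil of quartics. A fiber of the pencil is nef and has degree $4$
against $K_V$, so $-K_V$ is not pseudo-effective. The surface $V$ is a
blowup of the quintic del Pezzo surface $V_0$, which is
K\"ahler--Einstein and has no holomorphic vector fields. By \cite{AP},
some rational ample class $L$ close to the pullback of $-K_{V_0}$
contains a metric of constant scalar curvature. It satisfies
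$K_V\cdot L<0$. Replace $L$ by a multiple such that $H^i(V,L^m)=0$ for
$i>0$ and $m\geq0$. Then $X=J(V,L)$ is K-semistable and has rational
singularities.

Suppose that $(X,\Delta)$ is log canonical, and let $\alpha\geq0$ be the
log discrepancy of $E$. Near $E$ we have
$K_Y+\mu_*^{-1}\Delta+E=\mu^*(K_X+\Delta)+\alpha E$. Restricting to a
general fiber $V$ of $E\to\mu(E)$ gives
$-K_V\equiv(\mu_*^{-1}\Delta)|_V+\alpha L$. This class is
pseudo-effective, a contradiction.
\end{ex}

\end{document}
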